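\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\av}[1]{\big\langle\!\big\langle #1\big\rangle\!\big\rangle}

\begin{document}

\title[Anomalous dissipation and the dual cascade]{Anomalous dissipation and the dual cascade for 2D Navier-Stokes equations with time-periodic forcing and degenerate stochastic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D Navier-Stokes equations driven by a time-periodic force on the gravest mode and a finite dimensional white noise, both independent of the viscosity $\nu$. The fluid fills a disc with a free-slip wall, or the torus subject to two discrete symmetries. We prove that, as $\nu\to0$, every periodic invariant measure exhibits anomalous dissipation of enstrophy and a dual cascade with explicit constant fluxes, provided the noise is not a pure shear. On the torus we obtain an inertial range of algebraic length and the third-order laws. We also identify the inviscid limit of the rescaled invariant measures, and show that solutions reach it in a time of order $\nu^{-1}\log\nu^{-1}$. In the disc the anomalous dissipation persists for an open set of forces. The noise need not be small or hypoelliptic, and no friction or hyperviscosity is added.
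\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the statistics, as the viscosity $\nu$ tends to zero, of the incompressible 2D Navier-Stokes equations with a time-periodic force and a degenerate noise. The vorticity $w$ solves
\begin{equation}\label{NS}
dw+B(w)\,dt=\nu\Delta w\,dt+f(t,x)\,dt+G\,dW(t),\quad t>s,\qquad w(s)=w_0.
\end{equation}
Here $B(w)=(\K w)\cdot\nabla w$, the velocity is $\K w=\nabla^\perp(-\Delta)^{-1}w$, and $\nabla^\perp=(\partial_2,-\partial_1)$. We work in two settings.
\begin{enumerate}
\item[(T)] The fluid fills $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, and the state space is
\[
H=\{w\in L^2(\mathbb T^2):\ w(x_1,-x_2)=-w(x),\ \ w(-x_1,\pi-x_2)=w(x)\}.
\]
Both relations are symmetries of the equation. The first makes the channel $\mathcal O=\mathbb T\times(0,\pi)$ a container with free-slip walls.
\item[(D)] The fluid fills the unit disc $\mathcal O$, with polar coordinates $(r,\theta)$. The vorticity and the stream function vanish on the wall, and $H=L^2(\mathcal O)$. No symmetry is imposed.
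\end{enumerate}
Spatial integrals are taken over $\mathcal O$ and divided by its area. The inner product and norm of $H$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. Let $A=-\Delta$ with the Dirichlet condition on $\partial\mathcal O$. We write $H_k$ for the domain of $A^{k/2}$, $\|w\|_k=\|A^{k/2}w\|$ and $H_\infty=\bigcap_kH_k$.

A \emph{shear} is a function of $x_2$ alone in (T), and of $r$ alone in (D). The orthogonal projection $\Sh$ onto shears commutes with $A$. We choose orthonormal eigenfunctions $e_j$ of $A$, with eigenvalues $\lambda_1<\lambda_2\le\cdots$, so that each is a shear or is orthogonal to all shears. The gravest mode $e_1$ is a shear, positive in $\mathcal O$. It is $\sqrt2\sin x_2$ in (T) and a multiple of $J_0(\sqrt{\lambda_1}\,r)$ in (D).

The noise is $GW=\sum_{i=1}^dg_iW_i$, where $g_i\in H_\infty$ and the $W_i$ are independent two-sided Brownian motions. Put $g_i^\perp=g_i-\Sh g_i$ and
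\[
\epsilon=\frac12\sum_i\|g_i^\perp\|_{-1}^2,\qquad \eta=\frac12\sum_i\|g_i^\perp\|^2,\qquad \eta_*=\eta-\lambda_1\epsilon .
\]
Thus $\epsilon$ and $\eta$ are the rates at which energy and enstrophy are injected into the non-shear modes. We have $\eta_*\ge(1-\lambda_1/\lambda_2)\eta$, so $\eta_*>0$ unless every $g_i$ is a shear. The force satisfies one of the following conditions.
\begin{enumerate}
\item[(F)] $f=\alpha(t)e_1$, where $\alpha$ is continuous and $\mathcal T$-periodic with mean $\bar\alpha>0$.
\item[(F$'$)] The setting is (D), $f\in H_\infty$ is independent of time, and $\|f-\bar\alpha e_1\|_8\le\delta\bar\alpha$ for some $\bar\alpha>0$ and $\delta\le\delta_0$. Here $\delta_0$ is a small absolute constant.
\end{enumerate}
In (T), condition (F) is Kolmogorov forcing. We compare solutions with the Gaussian shear flow
\begin{equation}\label{wbar}
\bar w(t)=\int_{-\infty}^te^{-\nu A(t-t')}\big(\Sh f(t')\,dt'+\Sh G\,dW(t')\big).
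\end{equation}
Its mean is of order $\nu^{-1}$. Its fluctuations are of order $\nu^{-1/2}$, as would be those caused by $g_i^\perp$ if the nonlinear term were absent.

\medskip
\noindent{\bf Main Theorem.} {\it Let $f$ and $G$ be independent of $\nu$, and let $\nu\to0$.
\begin{enumerate}
\item Assume {\rm(F)}.
\begin{enumerate}[(i)]
\item After a time of order $\nu^{-1}\log\nu^{-1}$, every solution starting in a ball of radius $O(\nu^{-1})$ equals $\bar w+o(\nu^{-1/2})$ in mean square.
\item For every periodic invariant measure, the mean of $\nu\|w-\bar w\|^2$ tends to $0$, while the mean of $\nu\|\nabla(w-\bar w)\|^2$ tends to $\eta_*$.
\item Suppose that the noise acts on wavenumbers in $(K_-,K_+]$. The energy flux through $K$ tends to $-\epsilon$ for $\sqrt{\lambda_1}\le K\le K_-$. The enstrophy flux tends to $\eta_*$ for $K_+\le K\le K_\nu$, where $K_\nu\to\infty$. In {\rm(T)} one can take $K_\nu=\nu^{-1/12}$, and the third-order laws hold.
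\end{enumerate}
\item Assume {\rm(F$'$)}. Then {\rm(ii)} holds with the limit $\eta_*$ replaced by limit points in $[\eta_*/2,\,3\eta_*/2]$.
\end{enumerate}}
\medskip

The energy $\epsilon$ therefore moves to the gravest mode and carries the enstrophy $\lambda_1\epsilon$ with it. All the remaining enstrophy injected into non-shear modes is dissipated at wavenumbers tending to infinity. One Brownian motion is enough, for instance with $g_1=\cos x_1\sin x_2$ in (T).

Liu and Lu \cite{LL21} showed that \eqref{NS} on the torus has a unique, exponentially mixing periodic invariant measure if the noise satisfies the bracket condition of Hairer and Mattingly \cite{HM06} and the Grashof number of $f$ is small. If the Grashof number of the noise is small too, they showed that one random periodic solution attracts all others. They later removed the restriction on $f$ from the first statement \cite{LL22}. These theorems make the statistics well defined, but do not describe them at small viscosity. In the Main Theorem the two Grashof numbers grow like $\nu^{-2}$ and $\nu^{-3/2}$.

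The expected description is the dual cascade of Kraichnan and Batchelor \cite{Kra,Bat}, and the rigorous results on it have been conditional. Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} derived the third-order laws, with large-scale damping, from a hypothesis of weak anomalous dissipation. Dudley \cite{Dud} gave necessary and sufficient conditions, and \cite{CHS} uses the same hypothesis on the $\beta$-plane. A fixed linear friction prevents anomalous dissipation \cite{CR}. Unconditional results are known for passive scalars \cite{BCG,BBP}. When $f=0$ the rescaled invariant measures have limit points \cite{KS,GSV}, but it is not known whether the limit is unique. Sznitman and Widmayer \cite{SW} identify a limit for the energy and enstrophy of a Galerkin model with added stirring. We know of no published proof of anomalous enstrophy dissipation, or of the two constant fluxes, for \eqref{NS} with forces independent of $\nu$.

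Our regime is one in which a large-scale flow dominates, and the transfer is caused by its shear. This is the situation of the formal quasi-linear theory \cite{BNT,LBF}. We recall that Arbon and Bedrossian have studied such an averaging for small perturbations of Couette flow; see also \cite{Cou} for deterministic forcing near that flow. We do not obtain the spectrum $k^{-3}$. The case $f=0$, and the torus without symmetry, remain open.

The result concerns all invariant measures, so local stability cannot prove it. Moreover, the mean flow has Reynolds number $\mathrm{Re}\sim\nu^{-2}$, and energy estimates bound the relative size of the perturbation only by $\mathrm{Re}^{-1/4}$. This exceeds the size $\mathrm{Re}^{-1/3}$ covered by stability theorems such as \cite{MZ}. On the viscous time scale the nonlinear term has the coefficient $\nu^{-3/2}$. We avoid estimating it on that scale by using quantities that the Euler equation conserves exactly.

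There are three steps. First, Marchioro's combination of energy and enstrophy \cite{Mar} bounds every mode but the gravest. To rule out states in which the force does little work, we follow the total circulation, which can leave only through the wall. The test function is a boundary layer cutoff in the spirit of Kato \cite{Kat}.

Second, each shear Fourier coefficient of the perturbation agrees, up to a small quadratic error, with a Casimir $\int F(w)$. The nonlinear term drops out of its evolution, which is therefore almost an Ornstein-Uhlenbeck equation. Casimirs go back to Arnold's stability theory \cite{Arn}, and It\^o balances for them to Kuksin and Penrose \cite{KP}.

Third, the non-shear modes are carried to high frequency by the linearized Euler flow. In (T) we use the positive commutator of a Jacobi matrix with monotone entries, as in \cite{Dom}. In (D) we use the absence of $H_1$ eigenfunctions, as was done for passive scalars in \cite{CKRZ,BCG} and for Kolmogorov flow in \cite{LX}. The fluxes then follow from exact balance laws.

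\section{Preliminaries and main results}

Equation \eqref{NS} has a unique solution in $C([s,\infty);H)\cap L^2_{\rm loc}([s,\infty);H_1)$; see \cite{KS,BF}. It\^o's formula applies to $\langle w,\mathsf Vw\rangle$ when $\mathsf V$ is symmetric and bounded on $H$ and $H_1$. It also applies to $\int F(w)$ when $F\in C^2$, $F''$ is bounded and $F'(0)=0$; see \cite{Kry}. For $w\in H_1$ and Lipschitz $h$ we have
\begin{equation}\label{cons}
\langle B(w),A^{-1}w\rangle=0,\qquad \langle B(w),h(w)\rangle=0 .
\end{equation}

\subsection{Periodic invariant measures and fluxes}
Fix constants $R_p$. A solution is \emph{admissible} if $w_0$ is independent of the future increments of $W$ and $\E\|\nu w_0\|^p\le R_p$ for every $p\ge2$.

A \emph{periodic invariant measure} is a family $\mu_t=\mu_{t+\mathcal T}$ of probability measures on $H$ such that a solution with law $\mu_s$ at time $s$ has law $\mu_t$ at time $t\ge s$. Under (F$'$) any $\mathcal T>0$ may be used. One exists by the Krylov-Bogoliubov method, and we do not need it to be unique. By Kolmogorov's extension theorem, each is realized by a solution on $\mathbb R$ whose joint law with the increments of $W$ is invariant under the shift by $\mathcal T$. We call such a solution \emph{periodic in law}. It is admissible if the $R_p$ are large enough (Section \ref{sec:bounds}), which we assume. For such a solution we write
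\[
\av{\Theta}=\frac1{\mathcal T}\int_0^{\mathcal T}\E\,\Theta(t)\,dt .
\]

Let $w_j=\langle w,e_j\rangle$, and let $P_K$ be the projection onto the modes with $\lambda_j\le K^2$. The nonlinear term removes enstrophy from the mode $j$ at the mean rate $\tf_j=\av{\langle B(w),e_j\rangle w_j}$. The fluxes of energy and enstrophy through the wavenumber $K$ are
\[
\Pi^E(K)=\sum_{\lambda_j\le K^2}\frac{\tf_j}{\lambda_j},\qquad \Pi^Z(K)=\sum_{\lambda_j\le K^2}\tf_j .
\]
A positive flux is directed toward small scales. By \eqref{cons}, $\sum_j\tf_j/\lambda_j=\sum_j\tf_j=0$.

In (T) let $u=\K w$ and $\delta_yw=w(\cdot+y)-w$. The structure functions $\mathcal S_w(\ell)$ and $\mathcal S_u(\ell)$ are the averages, over $x\in\mathbb T^2$ and unit vectors $n$, of
\[
\av{|\delta_{\ell n}w|^2\,\delta_{\ell n}u\cdot n}\qquad\text{and}\qquad\av{|\delta_{\ell n}u|^2\,\delta_{\ell n}u\cdot n}.
\]

\subsection{Main results}
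Constants $C$ do not depend on $\nu$, on $s$ or on the admissible solution. We take $\nu$ small, and in particular $\nu\mathcal T\le1$.

\begin{theorem}[Inviscid limit]\label{thm:limit}
Assume {\rm(F)}. There is $C_0$ such that $\nu\,\E\|w(t)-\bar w(t)\|^2\to0$ as $\nu\to0$, uniformly over admissible solutions and times $t\ge s+C_0\nu^{-1}\log\nu^{-1}$.
\end{theorem}

The law of $\sqrt\nu\,(\bar w-\E\bar w)$ is a Gaussian measure on shears that depends neither on $t$ nor on $\nu$. It is thus the limit of all periodic invariant measures, centered and rescaled in the same way. Theorem \ref{thm:limit} is a counterpart at large Grashof numbers of the laminar theorem of \cite{LL21}. It does not assert that the attractor is a single point for fixed $\nu$.

Define
\[
\tf_1^*=-\lambda_1\epsilon,\qquad \tf_j^*=\frac12\sum_i\langle g_i^\perp,e_j\rangle^2\quad(j\ge2),
\]
so that $\sum_j\tf_j^*/\lambda_j=0$ and $\sum_j\tf^*_j=\eta_*$.

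\begin{theorem}[Anomalous dissipation and dual cascade]\label{thm:cascade}
Assume {\rm(F)}. There are $K_\nu\to\infty$ and $\varepsilon_\nu\to0$ such that every solution periodic in law satisfies
\begin{gather}
\nu\av{\|P_{K_\nu}(w-\bar w)\|_1^2}\le\varepsilon_\nu,\qquad\Big|\nu\av{\|w-\bar w\|_1^2}-\eta_*\Big|\le\varepsilon_\nu,\label{anom}\\
\sum_{\lambda_j\le K_\nu^2}|\tf_j-\tf_j^*|+\sum_j\frac{|\tf_j-\tf_j^*|}{\lambda_j}\le\varepsilon_\nu.\label{transfer}
\end{gather}
In particular, for $\sqrt{\lambda_1}\le K\le K_\nu$,
\[
\Big|\Pi^E(K)+\frac12\sum_i\|(1-P_K)g_i^\perp\|_{-1}^2\Big|\le\varepsilon_\nu,\qquad
\Big|\Pi^Z(K)-\eta_*+\frac12\sum_i\|(1-P_K)g_i^\perp\|^2\Big|\le\varepsilon_\nu.
\]
In {\rm(T)} one can take $K_\nu=\nu^{-1/12}$ and $\varepsilon_\nu=C\nu^{1/12}$.
\end{theorem}

\begin{theorem}[Third-order laws]\label{thm:third}
Assume {\rm(F)} in the setting {\rm(T)}. For every solution periodic in law and $0<\ell\le1$,
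\[
\Big|\frac{\mathcal S_w(\ell)}{\ell}+2\eta_*\Big|\le C\Big(\ell^2+\nu^{\frac1{12}}+\big(\nu^{\frac1{12}}/\ell\big)^{\frac32}\Big),\qquad
\Big|\frac{\mathcal S_u(\ell)}{\ell^3}-\frac{\eta_*}4\Big|\le C\big(\ell^2+\nu^{\frac1{12}}\ell^{-2}\big).
\]
If $P_{K_-}g_i^\perp=0$ for all $i$, then, with an absolute constant $C_1$,
\[
\Big|\frac{\mathcal S_u(\ell)}{\ell}-2\epsilon\Big|\le C_1\epsilon\big(\ell^2+(K_-\ell)^{-\frac32}\big)+C\nu^{\frac1{12}}.
\]
\end{theorem}

The first estimate is the law predicted by Eyink \cite{Eyi}. All three have the form obtained conditionally in \cite{BCPW}. We do not expect the exponent $1/12$ to be sharp.

\begin{theorem}[Nearby forces]\label{thm:open}
There are absolute constants $\delta_0,C_1>0$, with $C_1\delta_0\le1/2$, such that under {\rm(F$'$)} all solutions periodic in law satisfy
\[
\lim_{\nu\to0}\nu\av{\|w-\bar w\|^2}=0,\qquad\limsup_{\nu\to0}\Big|\nu\av{\|w-\bar w\|_1^2}-\eta_*\Big|\le C_1\delta\,\eta_* .
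\]
If $f$ and all $g_i$ lie in the range of $P_K$, then also $\Pi^E(K)\to0$ and $\limsup_{\nu\to0}|\Pi^Z(K)-\eta_*|\le C_1\delta\,\eta_*$.
\end{theorem}

\subsection{Slow variables}
We take $s=0$ and use the time $\tau=\nu t$. We write $W$ again for the Brownian motion $\sqrt\nu\,W(\tau/\nu)$, and set $\omega=\sqrt\nu\,w$ and $\Lambda=\nu^{-3/2}$. Then $\sqrt\nu\,\E\bar w=Mw_*$, where
\begin{align*}
&w_*=e_1,&&M=\sqrt\nu\int_{-\infty}^te^{-\nu\lambda_1(t-t')}\alpha(t')\,dt',&&f_*=0&&\text{under (F)},\\
&w_*=\frac{\lambda_1}{\bar\alpha}A^{-1}\Sh f,&&M=\frac{\bar\alpha}{\lambda_1\sqrt\nu},&&f_*=\frac{\lambda_1}{\bar\alpha}(f-\Sh f)&&\text{under (F$'$)}.
\end{align*}
Since $\alpha-\bar\alpha$ has a bounded primitive, in both cases
\begin{equation}\label{M}
\sqrt\nu\,M=\bar\alpha/\lambda_1+O(\nu),\qquad|dM/d\tau|\le CM.
\end{equation}
Put
\[
X=\omega-Mw_*,\qquad Y=\sqrt\nu\,\bar w-Mw_*,\qquad R=X-Y=\sqrt\nu\,(w-\bar w),\qquad q=X-\Sh X=R-\Sh R.
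\]
Then
\begin{equation}\label{X}
dX=\big(-\Lambda B(\omega)-AX+Mf_*\big)d\tau+G\,dW,\qquad dY=-AY\,d\tau+\Sh G\,dW.
\end{equation}
The process $Y$ is stationary, its law does not depend on $\nu$, and every $\|Y\|_k$ has all moments. Since $B$ vanishes on shears,
\[
B(\omega)=MLX+B(X),\qquad LX=\K w_*\cdot\nabla X+\K X\cdot\nabla w_* .
\]

Let $Q=1-\lambda_1A^{-1}$ and $\gamma=1-\lambda_1/\lambda_2$. Then $Qe_1=0$, and $\gamma\le Q\le1$ on the orthogonal complement of $e_1$. In (T) we have $L=\sqrt2\cos x_2\,\partial_1Q$. In (D), with $\psi_*=A^{-1}w_*$,
\begin{equation}\label{L}
L=\Xi\,\partial_\theta Q_*,\qquad\Xi=-\frac{w_*'}{\lambda_1r},\qquad Q_*=\sigma-\lambda_1A^{-1},\qquad\sigma=\frac{\lambda_1\psi_*'}{w_*'} .
\end{equation}
If $w_*=e_1$, then $\sigma=1$, and $\Xi>0$ on $[0,1]$ because the first positive zero of $J_1$ exceeds that of $J_0$.

A smooth radial function is a smooth function of $r^2$, and its $C^2$ norm in that variable is controlled by its $C^4$ norm in $x$. Under (F$'$) we have $\|w_*-e_1\|_{10}\le C\delta$. So for small $\delta_0$ we still have $\Xi>0$ on $[0,1]$, and $|\sigma-1|\le C\delta\le\gamma/2$.

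We write $[U]_p=(\E|U|^p)^{1/p}$. A bound holds \emph{after the transient} if it holds for all admissible solutions and all $\tau\ge C\log\nu^{-1}$, for some $C$. For a solution periodic in law such a bound holds for all $\tau$, and $\av\Theta\le2\int_\tau^{\tau+1}\E\Theta$ when $\Theta\ge0$.

\section{Convergence to the shear flow: anomalous dissipation and cascade}

Theorems \ref{thm:limit} and \ref{thm:cascade} rest on the next two results.

\begin{proposition}[Lyapunov structure]\label{prop:bound}
Assume {\rm(F)} or {\rm(F$'$)}. For each $p\ge2$, after the transient,
\[
\big[\|X(\tau)\|\big]_p+\Big[\int_\tau^{\tau+1}\|X\|_1^2\Big]_p\le C_p .
\]
\end{proposition}

The proof is in Section \ref{sec:bounds} for (F) and in Section \ref{sec:open} for (F$'$). It uses nothing from the present section except the identity \eqref{Z} below.

\begin{theorem}\label{thm:key}
Assume {\rm(F)} or {\rm(F$'$)}. There are positive numbers $\beta_\nu\to0$ such that $\int_\tau^{\tau+1}\E\|R\|^2\le\beta_\nu$ after the transient. In {\rm(T)} one can take $\beta_\nu=C\nu^{1/6}$, and moreover $\int_\tau^{\tau+1}\E\|P_KR\|_1^2\le C\nu^{1/12}$ for $K=\nu^{-1/12}$.
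\end{theorem}

We first deduce Theorem \ref{thm:cascade}, and then prove Theorem \ref{thm:key}.

\subsection{The cascade by convergence}
Under (F) we have $QX=Q\omega$, which is orthogonal to $B(\omega)$ by \eqref{cons}. Hence $Z(X):=\langle X,QX\rangle$ satisfies
\begin{equation}\label{Z}
dZ(X)=\Big(-2\langle AX,QX\rangle+\sum_iZ(g_i)\Big)d\tau+2\langle QX,G\,dW\rangle .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:cascade}]
Let $K_\nu=\nu^{-1/12}$ in (T) and $K_\nu=\beta_\nu^{-1/4}$ in (D). The first bound in \eqref{anom} follows from Theorem \ref{thm:key}; in (D) we use $\|P_KR\|_1\le K\|R\|$.

The identity \eqref{Z} also holds for $Y$, with $\Sh g_i$ in place of $g_i$. Average both identities and subtract. Since $\langle AX,QX\rangle=\|X\|_1^2-\lambda_1\|X\|^2$ and $\sum_iZ(g_i^\perp)=2\eta_*$, we get
\[
\av{\|R\|_1^2}=\eta_*+\av{\lambda_1\|R\|^2-2\langle R,(A-\lambda_1)Y\rangle}=\eta_*+O(\beta_\nu^{1/2}).
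\]
This is the second bound in \eqref{anom}.

For $j\ge2$ the force does not act on $e_j$, and $X_j=\sqrt\nu\,w_j$. It\^o's formula for $w_j^2$ and $Y_j^2$ gives
\begin{equation}\label{tj}
\tf_j=\frac12\sum_i\langle g_i,e_j\rangle^2-\lambda_j\av{X_j^2},\qquad\lambda_j\E Y_j^2=\frac12\sum_i\langle\Sh g_i,e_j\rangle^2 .
\end{equation}
Therefore $\tf_j-\tf_j^*=-\lambda_j\av{R_j^2+2R_jY_j}$ for $j\ge2$. By the Cauchy-Schwarz inequality,
\[
\sum_{j\ge2}\frac{|\tf_j-\tf_j^*|}{\lambda_j}\le C\beta_\nu^{1/2},\qquad
\sum_{j\ge2,\ \lambda_j\le K^2}|\tf_j-\tf_j^*|\le\av{\|P_KR\|_1^2}+C\beta_\nu^{1/2}.
\]
The term $j=1$ is controlled by the first sum, because $\sum_j(\tf_j-\tf_j^*)/\lambda_j=0$. This proves \eqref{transfer}, and the flux formulas follow by summation.
\end{proof}

\subsection{The shear modes}
Let $e_j$ be a shear. Then $e_j=h(w_*)$ for a smooth function $h$ on the range of $w_*$, with $h(0)=0$. In (D) this holds because $w_*$ has nonzero derivative as a function of $r^2$. In (T) the second symmetry forces $e_j=\pm\sqrt2\sin nx_2$ with $n$ odd, and $\sin nx_2=\pm T_n(\sin x_2)$ for the Chebyshev polynomial $T_n$.

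Extend $h$ to $\mathbb R$ as a $C^1$ function that is affine on each side of the range of $w_*$. Put
\[
\kappa_j=1+\lambda_j\|h'\|_\infty+\mathrm{Lip}(h').
\]
In (T), the bounds $|T_n'|\le n^2$ and $|T_n''|\le n^4$ on $[-1,1]$ give $\kappa_j\le Cn^4$.

\begin{lemma}\label{lem:shear}
Suppose that $\int_\tau^{\tau+1}\E\|q\|^2\le b_\nu^2$ after the transient. Then, after a transient that does not depend on $j$, every shear mode satisfies
\[
[R_j(\tau)]_2\le C\kappa_j\big(\sqrt\nu+\|f_*\|_\infty b_\nu\big).
\]
\end{lemma}

\begin{proof}
Let $F'=h$ and consider
\[
\Phi=M\int\big(F(w_*+X/M)-F(w_*)\big).
\]
By Taylor's formula and \eqref{M},
\begin{equation}\label{Phi}
|\Phi-X_j|\le C\sqrt\nu\,\|h'\|_\infty\|X\|^2 .
\end{equation}
The gradient of $\Phi$ in $X$ is $h(\omega/M)\in H_1$. It is orthogonal to $B(\omega)$ by \eqref{cons}, so the term with $\Lambda$ is absent from $d\Phi$. We estimate the other terms.

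For the viscous term, write
\[
\nabla\big(h(\omega/M)-e_j\big)=\big(h'(\omega/M)-h'(w_*)\big)\nabla w_*+M^{-1}h'(\omega/M)\nabla X .
\]
Thus $\|h(\omega/M)-e_j\|_1\le C\kappa_j\sqrt\nu\,\|X\|_1$, and
\[
\langle AX,h(\omega/M)\rangle=\lambda_jX_j+O(\kappa_j\sqrt\nu\,\|X\|_1^2).
\]
The It\^o correction is $(2M)^{-1}\sum_i\int h'(\omega/M)g_i^2=O(\kappa_j\sqrt\nu)$. The time dependence of $M$ contributes
\[
\frac{dM}{d\tau}\int\Big(F(w_*+X/M)-F(w_*)-h(w_*+X/M)\frac XM\Big)=O(\kappa_j\sqrt\nu\,\|X\|^2).
\]
Finally, $f_*$ is orthogonal to all shears, so
\[
M\langle f_*,h(\omega/M)\rangle=\langle f_*h'(w_*),q\rangle+O(\kappa_j\sqrt\nu\,\|X\|^2).
\]

Together with \eqref{Phi}, these estimates show that $U=\Phi-Y_j$ solves $dU=(-\lambda_jU+\rho)\,d\tau+\varsigma\cdot dW$, where
\[
|\rho|\le C\kappa_j\big(\sqrt\nu\,(1+\|X\|_1^2)+\|f_*\|_\infty\|q\|\big),\qquad
|\varsigma_i|=|\langle h(\omega/M)-e_j,g_i\rangle|\le C\kappa_j\sqrt\nu\,\|X\| .
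\]
At the end of the transient of Proposition \ref{prop:bound} we have $[U]_2\le C\kappa_j$. Apply Lemma \ref{lem:sde}(a) and wait a further time $\log\nu^{-1}$. This gives the stated bound for $U$, and by \eqref{Phi} for $R_j$.
\end{proof}

\subsection{The non-shear modes}

\begin{lemma}\label{lem:torus}
In {\rm(T)}, after the transient, $\int_\tau^{\tau+1}\E\|q\|_{-3/2}^2\le C\sqrt\nu$.
\end{lemma}

\begin{proof}
The non-shear part of $H$ has the orthonormal basis
\[
e_{k,n}=2\cos\big(kx_1+(n-1)\tfrac\pi2\big)\sin nx_2,\qquad k,n\ge1,
\]
with eigenvalues $\lambda_{k,n}=k^2+n^2$. With $e_{k,0}=0$ we have $\cos x_2\,\partial_1e_{k,n}=\frac k2(e_{k,n+1}-e_{k,n-1})$.

Let $a_{k,n}=1-1/\lambda_{k,n}$ and $z_{k,n}=a_{k,n}\langle X,e_{k,n}\rangle$ for $n\ge1$, and set $a_{k,0}=z_{k,0}=0$. Then
\[
\langle LX,e_{k,n}\rangle=\frac k{\sqrt2}(z_{k,n-1}-z_{k,n+1}).
\]
Consider the quadratic form $\mathcal V(X)=\sum_{k,n\ge1}z_{k,n}z_{k,n+1}$. Its gradient $D\mathcal V$ has the coefficients $a_{k,n}(z_{k,n-1}+z_{k,n+1})$, and is a bounded operator on $H$ and $H_1$. For $X\in H_1$,
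\[
\langle LX,D\mathcal V(X)\rangle=\sum_{k,n\ge1}\frac k{\sqrt2}\,a_{k,n}(z_{k,n-1}^2-z_{k,n+1}^2)=\sum_{k,n\ge1}\frac k{\sqrt2}(a_{k,n+1}-a_{k,n-1})z_{k,n}^2 .
\]
For $n\ge2$,
\[
a_{k,n+1}-a_{k,n-1}=\frac{4n}{\lambda_{k,n-1}\lambda_{k,n+1}}\ge\frac n{\lambda_{k,n}^2}.
\]
The same lower bound holds for $n=1$, since $a_{k,2}\ge4/5$. Using $kn\ge(\lambda_{k,n}/2)^{1/2}$ and $a_{k,n}\ge1/2$, we obtain
\[
\langle LX,D\mathcal V(X)\rangle\ge\tfrac18\|q\|_{-3/2}^2 .
\]

Agmon's inequality $\|\K X\|_\infty\le C\|X\|^{1/2}\|X\|_1^{1/2}$ gives $|\langle B(X),D\mathcal V(X)\rangle|\le C\|X\|^{3/2}\|X\|_1^{3/2}$. Now apply It\^o's formula to $\mathcal V(X)$ on $[\tau,\tau+1]$ and divide by $\Lambda$:
\[
\frac18\int_\tau^{\tau+1}M\,\E\|q\|_{-3/2}^2\le C\int_\tau^{\tau+1}\E\|X\|^{3/2}\|X\|_1^{3/2}+\frac C\Lambda .
\]
The right side is bounded by H\"older's inequality and Proposition \ref{prop:bound}. The claim follows from \eqref{M}.
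\end{proof}

In (D), for $m\ge1$, let $\mathcal H_m$ be the complex space of $L^2$ functions of the form $\chi(r)e^{im\theta}$. On $\mathcal H_m$ we have $Q_*\ge\gamma/2$, so $(\chi,\chi')_*=\langle Q_*\chi,\chi'\rangle$ is an equivalent Hermitian inner product. By \eqref{L}, $L=imT$ on $\mathcal H_m$, where $T=\Xi Q_*$ is bounded and self-adjoint for this product. Lemma \ref{lem:eigen} shows that $T$ has no eigenvector in $H_1$.

\begin{lemma}\label{lem:disc}
In {\rm(D)} there are $b_\nu\to0$ such that $\int_\tau^{\tau+1}\E\|q\|^2\le b_\nu^2$ after the transient.
\end{lemma}

\begin{proof}
Take any sequence $\nu_n\to0$, with admissible solutions and times $\tau_n$ after the transient, and write $\mathsf E_n=\int_{\tau_n}^{\tau_n+1}\E$. Since $\mathsf E_n\|X\|_1^2\le C$, it suffices to show that $\mathsf E_nX_j^2\to0$ for each non-shear $e_j$.

Fix $m\ge1$, let $z$ be the projection of $X$ onto $\mathcal H_m$, and define the covariance operators
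\[
\Gamma_n\chi=\mathsf E_n\big((\chi,z)_*\,z\big).
\]
They are nonnegative and self-adjoint, and $\|\Gamma_n\chi\|_1\le C\|\chi\|$. Every subsequence therefore has a further subsequence converging in the weak operator topology. The limit $\Gamma$ is nonnegative, self-adjoint and bounded from $\mathcal H_m$ to $H_1$. In particular it is compact. We must show that $\Gamma=0$.

Let $\chi,\chi'\in\mathcal H_m$ be such that $Q_*\chi,Q_*\chi'\in H_\infty$. Such vectors are dense. We have $|\langle B(X),Q_*\chi\rangle|\le C_\chi\|X\|^2$, and $M\le C\Lambda$. So by \eqref{X} the drift of $(z,\chi)_*$ is
\[
-im\Lambda M(Tz,\chi)_*+O\big(\Lambda(1+\|X\|^2)\big).
\]
Apply It\^o's formula to $(z,\chi')_*\overline{(z,\chi)_*}$, divide by $\Lambda$, and use Proposition \ref{prop:bound}. This gives
\[
\mathsf E_n\,M\Big((Tz,\chi')_*\overline{(z,\chi)_*}-(z,\chi')_*\overline{(Tz,\chi)_*}\Big)=O(1).
\]
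Multiply by $\sqrt{\nu_n}$ and pass to the limit using \eqref{M}. We find $(\Gamma\chi,T\chi')_*=(\Gamma T\chi,\chi')_*$, so $\Gamma$ commutes with $T$.

If $\Gamma\ne0$, it has a positive eigenvalue. The eigenspace is finite dimensional, lies in $H_1$, and is invariant under $T$. It therefore contains an eigenvector of $T$, contrary to Lemma \ref{lem:eigen}.
\end{proof}

\subsection{Convergence to the shear flow}

\begin{proof}[Proof of Theorem \ref{thm:key}]
For every $K$,
\[
\|R\|^2\le\|P_K\Sh R\|^2+\|P_Kq\|^2+K^{-2}\|R\|_1^2 ,
\]
and $\int_\tau^{\tau+1}\E\|R\|_1^2\le C$. In (D), use Lemmas \ref{lem:disc} and \ref{lem:shear}, letting first $\nu\to0$ and then $K\to\infty$.

In (T) we have $f_*=0$, so Lemma \ref{lem:shear} gives $\E R_j^2\le Cn^8\nu$ for the shear mode with $\lambda_j=n^2$. With Lemma \ref{lem:torus} this yields
\[
\int_\tau^{\tau+1}\E\|P_KR\|_k^2\le C\big(K^{9+2k}\nu+K^{3+2k}\sqrt\nu\big),\qquad k=0,1 .
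\]
For $K=\nu^{-1/12}$ the right side is $C\nu^{1/4}$ if $k=0$ and $C\nu^{1/12}$ if $k=1$. Since $K^{-2}=\nu^{1/6}$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $\tau-1$ lie after the transient. By Theorem \ref{thm:key} there is $\tau'\in[\tau-\beta_\nu^{1/2},\tau]$ with $\E\|R(\tau')\|^2\le\beta_\nu^{1/2}$. By \eqref{Z}, $\E Z(X)$ increases at a bounded rate, while $\E Z(Y)$ is constant. Hence
\[
\E Z(X(\tau))\le\E Z(X(\tau'))+C\beta_\nu^{1/2}\le\E Z(Y)+C\beta_\nu^{1/4}.
\]
Now $Z(R)=Z(X)-Z(Y)-2\langle R,QY\rangle$, and $\E|\langle R,QY\rangle|\le\sum_j[R_j]_2[Y_j]_2$, where only shear modes contribute. Each such $[R_j(\tau)]_2$ is bounded, and tends to zero uniformly by Lemma \ref{lem:shear}. Also $\sum_j[Y_j]_2<\infty$. So $\E Z(R(\tau))\to0$ uniformly. The theorem follows from $\|R\|^2\le R_1^2+Z(R)/\gamma$ and Lemma \ref{lem:shear} with $j=1$, where $R_1=\langle R,e_1\rangle$.
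\end{proof}

\section{The third-order laws}

We use the K\'arm\'an-Howarth-Monin relation, as in \cite{BCPW}. Let $\mathcal J(z)=2J_1(z)/z$. The average of the translations over the disc $|y|\le\ell$ is the operator $\mathcal J(\ell\sqrt A)$, and
\begin{equation}\label{J}
|\mathcal J(z)|\le\min(1,Cz^{-3/2}),\qquad\mathcal J(z)=1-z^2/8+O(z^4).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:third}]
In this proof integrals are normalized over $\mathbb T^2$. We have $\delta_yB(w)=u\cdot\nabla_x\delta_yw+\delta_yu\cdot\nabla_y\delta_yw$, and $u$ is divergence free. Together with $\langle w,B(w)\rangle=0$ this gives
\[
\frac12\,\mathrm{div}_y\int|\delta_yw|^2\,\delta_yu=\langle\delta_yw,\delta_yB(w)\rangle=-\langle w(\cdot+y)+w(\cdot-y),B(w)\rangle .
\]
The same computation for the velocity, in which the pressure drops out, gives this identity with $|\delta_yu|^2$ in place of $|\delta_yw|^2$ and with $A^{-1}B(w)$ in place of $B(w)$. Average over $|y|\le\ell$, use the divergence theorem, and take means:
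\begin{equation}\label{KHM}
\frac{\mathcal S_w(\ell)}\ell=-2\sum_j\mathcal J(\ell\sqrt{\lambda_j})\,\tf_j,\qquad
\frac{\mathcal S_u(\ell)}\ell=-2\sum_j\mathcal J(\ell\sqrt{\lambda_j})\,\frac{\tf_j}{\lambda_j}.
\end{equation}

By \eqref{tj}, Proposition \ref{prop:bound} and $\sum_j\tf_j=0$, we have $\sum_j|\tf_j|\le C$. We now replace $\tf_j$ by $\tf_j^*$ in \eqref{KHM}. By \eqref{transfer} and \eqref{J}, the error is at most $C\nu^{1/12}+C(K_\nu\ell)^{-3/2}$ in the first sum and $C\nu^{1/12}$ in the second.

The $\tf_j^*$ decay rapidly, $\sum_j\tf_j^*=\eta_*$ and $\sum_j\tf_j^*/\lambda_j=0$. Hence
\[
\sum_j\mathcal J(\ell\sqrt{\lambda_j})\tf_j^*=\eta_*+O(\ell^2),\qquad
\sum_j\mathcal J(\ell\sqrt{\lambda_j})\frac{\tf_j^*}{\lambda_j}=-\frac{\eta_*\ell^2}8+O(\ell^4).
\]
This proves the first two laws. If $P_{K_-}g_i^\perp=0$, the term $j=1$ of the last sum is $-\epsilon\mathcal J(\ell)$. The other terms add up to at most $C\epsilon(K_-\ell)^{-3/2}$ in absolute value, with $C$ from \eqref{J}. This proves the third law.
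\end{proof}

\section{Nearby forces have an anomaly of the same size}\label{sec:open}

In this section we assume (F$'$), so $M$ is constant. Constants that multiply $\delta$ are absolute. We replace $Z$ by an energy-Casimir functional adapted to $w_*$, and remove the effect of $f_*$ with a linear corrector.

Define $F'$ on the range of $w_*$ by $F'(w_*)=\lambda_1\psi_*$. Then $F'(0)=0$ and $F''(w_*)=\sigma$. When $w_*=e_1$ the function $F'$ is the identity. We can therefore extend $F$ smoothly to $\mathbb R$ so that $F''-1$ has compact support and $\|F''-1\|_{C^1}\le C\delta$.

Let $\zeta=1-r^2$. Angular momentum is conserved, that is, $\langle B(w),\zeta\rangle=0$. Indeed, with $\psi=A^{-1}w$, this quantity is a multiple of $\int\nabla\psi\cdot\nabla\partial_\theta\psi=0$. For $\kappa\ge0$ put
\[
\mathcal L_\kappa(X)=M^2\int\Big(F\Big(w_*+\frac XM\Big)-F(w_*)-F'(w_*)\frac XM\Big)-\frac{\lambda_1}2\|X\|_{-1}^2+\kappa\langle X,\zeta\rangle^2 .
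\]
Its gradient is
\[
D\mathcal L_\kappa=MF'(\omega/M)-\lambda_1A^{-1}\omega+2\kappa\langle X,\zeta\rangle\zeta ,
\]
which is orthogonal to $B(\omega)$.

Let $\varphi(x)=-(2\pi\Xi)^{-1}\int_0^{2\pi}\vartheta\,f_*(r,\theta+\vartheta)\,d\vartheta$. This function is smooth, vanishes on the wall, and satisfies $\Xi\,\partial_\theta\varphi=-f_*$ and $\|\nabla\varphi\|_\infty\le C\delta$. By \eqref{L},
\[
\langle LX,\varphi\rangle=\langle Q_*X,f_*\rangle,\qquad\langle f_*,\varphi\rangle=0 .
\]
Consequently the drift of $\widetilde{\mathcal L}_\kappa=\mathcal L_\kappa+\Lambda^{-1}\langle X,\varphi\rangle$ is
\begin{equation}\label{drift}
-\langle AX,D\mathcal L_\kappa\rangle+\mathcal E+\frac12\sum_iD^2\mathcal L_\kappa(g_i,g_i)-\Lambda^{-1}\langle AX,\varphi\rangle ,
\end{equation}
where
\[
\mathcal E=M\big\langle f_*,\,M(F'(\omega/M)-F'(w_*))-\sigma X\big\rangle-\langle B(X),\varphi\rangle .
\]
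Taylor's formula and an integration by parts give $|\mathcal E|\le C\delta\|X\|^2$.

\begin{proof}[Proof of Proposition \ref{prop:bound} under {\rm(F$'$)}]
The bounds on $F$ give
\[
\big|\mathcal L_0-\tfrac12Z(X)\big|\le C\delta\|X\|^2,\qquad\|D\mathcal L_0-QX\|_1\le C\delta\|X\|_1 .
\]
Write $X=X_1e_1+\xi$ with $\xi\perp e_1$. We have $\langle AX,\zeta\rangle=4\int X$, and both $\langle e_1,\zeta\rangle$ and $\int e_1$ are positive. So each of $\langle X,\zeta\rangle^2$ and $\langle X,\zeta\rangle\langle AX,\zeta\rangle$ is at least $cX_1^2-C\|\xi\|^2$. Also $Z(X)\ge\gamma\|\xi\|^2$ and $\langle AX,QX\rangle\ge\gamma\|\xi\|_1^2$.

Fix a small absolute $\kappa>0$, and then take $\delta_0$ small. We obtain
\[
c\|X\|^2\le\mathcal L_\kappa\le C\|X\|^2,\qquad\langle AX,D\mathcal L_\kappa\rangle-\mathcal E\ge c\|X\|_1^2 .
\]
Thus \eqref{drift} is at most $C-\frac c2\|X\|_1^2$. Apply Lemma \ref{lem:sde}(b) with $V$ a small multiple of $1+\widetilde{\mathcal L}_\kappa$ and $D=1+\|X\|_1^2$. Since $[V(0)]_p\le C_p\nu^{-1}$ for admissible solutions, the proposition follows.
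\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
The first limit, $\av{\|R\|^2}\to0$, is Theorem \ref{thm:key}. For the second we use that the mean of \eqref{drift} with $\kappa=0$ is zero. Below, $o(1)$ denotes a term whose mean tends to zero. We repeatedly use Proposition \ref{prop:bound} and $\int|X|^3\le C\|X\|^2\|X\|_1$.

By Taylor's formula,
\[
\mathcal E=\tfrac12\langle f_*F'''(w_*),X^2\rangle-\langle B(X),\varphi\rangle+o(1).
\]
The right side is a bounded quadratic form on $H$ that vanishes on shears. Since $X=Y+R$, we get $\mathcal E=o(1)$. The last term of \eqref{drift} is also $o(1)$, and $D^2\mathcal L_0(g_i,g_i)=\langle g_i,Q_*g_i\rangle+o(1)$.

Next,
\[
\langle AX,D\mathcal L_0\rangle=\int F''(\omega/M)|\nabla X|^2+M\int\big(F''(\omega/M)-\sigma\big)\nabla w_*\cdot\nabla X-\lambda_1\|X\|^2 .
\]
We have $|M(F''(\omega/M)-\sigma)-F'''(w_*)X|\le C\min(|X|,X^2/M)\le CM^{-1/2}|X|^{3/2}$. So the middle term equals
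\[
\int X\,\nabla\sigma\cdot\nabla X+o(1)=-\tfrac12\int X^2\Delta\sigma+o(1)=\int Y\,\nabla\sigma\cdot\nabla Y+o(1).
\]
In the first term expand $X=Y+R$. In the two terms containing $\nabla Y$ we may replace $F''(\omega/M)$ by $\sigma$, with error $o(1)$. The cross term is then $-2\langle R,\mathrm{div}(\sigma\nabla Y)\rangle=o(1)$. Altogether,
\[
\langle AX,D\mathcal L_0\rangle=\int F''(\omega/M)|\nabla R|^2+\langle AY,Q_*Y\rangle+o(1).
\]

It\^o's formula for $Y$ gives $\E\langle AY,Q_*Y\rangle=\frac12\sum_i\langle\Sh g_i,Q_*\Sh g_i\rangle$. Since $Q_*$ commutes with $\Sh$, we conclude that
\[
\lim_{\nu\to0}\av{\textstyle\int F''(\omega/M)|\nabla R|^2}=\frac12\sum_i\langle g_i^\perp,Q_*g_i^\perp\rangle .
\]
The right side differs from $\eta_*$ by at most $C\delta\eta\le C\delta\eta_*/\gamma$, and $|F''-1|\le C\delta$. This proves the second assertion, after decreasing $\delta_0$ if necessary.

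Finally, suppose that $f$ and the $g_i$ lie in the range of $P_K$. Then $\tf_j=-\lambda_j\av{R_j^2}$ for $\lambda_j>K^2$. Hence $\Pi^E(K)=\av{\|(1-P_K)R\|^2}\to0$ and $\Pi^Z(K)=\av{\|R\|_1^2}-\av{\|P_KR\|_1^2}$, where the last term tends to zero.
\end{proof}

\section{Appendix}

\subsection{Two moment estimates}
In the next lemma the processes are assumed to have finite moments, as they do in all our applications.

\begin{lemma}\label{lem:sde}
Let $p\ge2$.

{\rm(a)} If $dU=(-\lambda U+\rho)\,d\tau+\varsigma\cdot dW$ with $\lambda\ge1$, then for $\tau\ge\tau_0$,
\[
[U(\tau)]_p\le e^{-(\tau-\tau_0)}[U(\tau_0)]_p+C_p\sup_{\tau'\ge\tau_0}\Big(\Big[\int_{\tau'}^{\tau'+1}|\rho|\Big]_p+[\varsigma(\tau')]_p\Big).
\]

{\rm(b)} Let $dV=a\,d\tau+\varsigma\cdot dW$ with $0\le V\le D$, $a\le C-cD$ and $|\varsigma|^2\le C(1+V)$. Then
\[
[V(\tau)]_p\le e^{-c\tau/p}[V(0)]_p+C_p,\qquad\Big[\int_\tau^{\tau+1}D\Big]_p\le C_p\Big(1+\sup_{\tau'\ge\tau}[V(\tau')]_p\Big).
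\]
\end{lemma}

\begin{proof}
For (a), use variation of constants. Split the drift integral into unit intervals, and apply the Burkholder-Davis-Gundy and Minkowski inequalities to the stochastic integral.

For (b), It\^o's formula gives
\[
\frac d{d\tau}\E V^p\le-cp\,\E V^p+C_p\E(1+V)^{p-1}\le-c\,\E V^p+C_p,
\]
which yields the first bound. The second follows from $c\int_\tau^{\tau+1}D\le V(\tau)+C+\int_\tau^{\tau+1}\varsigma\cdot dW$ and the Burkholder-Davis-Gundy inequality.
\end{proof}

\subsection{The Lyapunov structure}\label{sec:bounds}
By the enstrophy identity, $V=D=\|\nu w\|^2$ satisfies the hypotheses of Lemma \ref{lem:sde}(b). Hence, for all admissible solutions and $\tau\ge0$,
\begin{equation}\label{crude}
\big[\|X(\tau)\|\big]_p\le C_p\nu^{-1/2}.
\end{equation}
For a periodic invariant measure, apply the same estimate to each initial point and integrate $\min(V^p,n)$. Let the time tend to infinity along periods, and then let $n\to\infty$. This gives $\int\|\nu w\|^{2p}\,d\mu_t\le C_p$, so solutions periodic in law are admissible.

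\begin{proof}[Proof of Proposition \ref{prop:bound} under {\rm(F)}]
Write $X=X_1e_1+\xi$ with $\xi\perp e_1$. By \eqref{crude}, the initial term in each application of Lemma \ref{lem:sde} below is at most a power of $\nu^{-1}$. It therefore becomes bounded after a time $C\log\nu^{-1}$.

\emph{Step 1: the higher modes.} We have $\gamma\|\xi\|^2\le Z(X)\le\|\xi\|_1^2$ and $\langle AX,QX\rangle\ge\gamma\|\xi\|_1^2$. By \eqref{Z}, Lemma \ref{lem:sde}(b) applies with $V=Z(X)$ and $D=\|\xi\|_1^2$. So after the transient
\begin{equation}\label{xi}
\big[\|\xi(\tau)\|\big]_p+\Big[\int_\tau^{\tau+1}\|\xi\|_1^2\Big]_p\le C_p .
\end{equation}
It remains to bound $[X_1]_p$, for which \eqref{crude} gives only $C_p\nu^{-1/2}$.

\emph{Step 2: the circulation.} For small $\ell>0$ let $\zeta=\min(e_1/\ell,1)\in H_1$ and $\mathcal O_\ell=\{x\in\mathcal O:e_1(x)<\ell\}$. Since $\nabla e_1\ne0$ on $\partial\mathcal O$, the set $\mathcal O_\ell$ is a layer of width at most $C\ell$ along the boundary. We have $\langle e_1,\zeta\rangle\ge c$ and $\|\zeta\|_1\le C\ell^{-1/2}$.

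Now $\K e_1\cdot\nabla\zeta=0$. Also $\int e_1\,\K\xi\cdot\nabla\zeta=0$, because $e_1\nabla\zeta$ is a gradient. Hence
\[
\langle B(\omega),\zeta\rangle=-\int\omega\,\K\omega\cdot\nabla\zeta=-\frac1\ell\int_{\mathcal O_\ell}\xi\,v,\qquad v=\K\xi\cdot\nabla e_1 .
\]
Both $\xi$ and $v$ vanish on $\partial\mathcal O$, the latter because $\K\xi$ is tangent to it. Elliptic regularity gives $\|v\|_{H^2}\le C\|\xi\|_1$. By Poincar\'e's inequality in the layer, and the trace inequality on curves parallel to the boundary,
\[
\|\xi\|_{L^2(\mathcal O_\ell)}\le C\ell\|\xi\|_1,\qquad\|v\|_{L^2(\mathcal O_\ell)}\le C\ell\|\nabla v\|_{L^2(\mathcal O_\ell)}\le C\ell^{3/2}\|\xi\|_1 .
\]
Therefore $|\langle B(\omega),\zeta\rangle|\le C\ell^{3/2}\|\xi\|_1^2$.

Put $U=\langle X,\zeta\rangle/\langle e_1,\zeta\rangle$, so that $|U-X_1|\le C\|\xi\|$. By \eqref{X}, $dU=(-\lambda_1U+\rho)\,d\tau+\varsigma\cdot dW$ with $|\varsigma|\le C$ and
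\[
|\rho|\le C\big(\ell^{-1/2}\|\xi\|_1+\Lambda\ell^{3/2}\|\xi\|_1^2\big).
\]
The choice $\ell=\nu^{3/4}$ gives $|\rho|\le C\nu^{-3/8}(1+\|\xi\|_1^2)$. By Lemma \ref{lem:sde}(a) and \eqref{xi}, for every $p$ and after the transient,
\[
\big[\|X\|\big]_p\le C_p\nu^{-3/8}.
\]

\emph{Step 3: the energy.} Now let
\[
U=X_1+\frac{\lambda_1}{2M}\|X\|_{-1}^2 .
\]
Its gradient is $\lambda_1M^{-1}A^{-1}\omega$, which is orthogonal to $B(\omega)$. Its drift is therefore
\[
-\lambda_1X_1-\frac{\lambda_1}M\|X\|^2-\frac{\lambda_1}{2M^2}\frac{dM}{d\tau}\|X\|_{-1}^2+\frac{\lambda_1}{2M}\sum_i\|g_i\|_{-1}^2 .
\]
By \eqref{M}, $dU=(-\lambda_1U+\rho)\,d\tau+\varsigma\cdot dW$ with $|\rho|\le C\sqrt\nu\,(1+\|X\|^2)$ and $|\varsigma|\le C(1+\sqrt\nu\,\|X\|)$. Also $|U-X_1|\le C\sqrt\nu\,\|X\|^2$.

Suppose that $[\|X\|]_{2p}\le C\nu^{-b}$ after the transient, for some $b\le1/2$. Lemma \ref{lem:sde}(a) and \eqref{xi} then give $[\|X\|]_p\le C(1+\nu^{1/2-2b})$ after a longer transient. Starting from $b=3/8$, one application gives $b=1/4$ and a second gives $b=0$. Together with \eqref{xi}, this proves the proposition.
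\end{proof}

\subsection{Absence of regular eigenfunctions in the disc}
The proof uses the classical substitution of Howard \cite{How} in Rayleigh's equation.

\begin{lemma}\label{lem:eigen}
For $m\ge1$, the operator $T=\Xi Q_*$ on $\mathcal H_m$ has no eigenvector in $H_1$.
\end{lemma}

\begin{proof}
Let $T\chi=c\chi$ with $\chi\in H_1\cap\mathcal H_m$, and let $\phi=A^{-1}\chi$. We identify functions with their radial profiles. Since $c$ is real, we may take $\chi$ real. The profile $\chi$ lies in $H^1_{\rm loc}((0,1])$, and $\chi(1)=0$. As a function on the disc, $\phi\in H^3\subset C^1$. Hence $\phi=O(r)$ and $\phi'$ is bounded.

Let $\Delta_m=\partial_r^2+r^{-1}\partial_r-m^2r^{-2}$, and define
\[
\phi_0=-\psi_*'-cr,\qquad\chi_0=-w_*'=\lambda_1r\,\Xi .
\]
We have $-\Delta_m\phi=\chi$, and differentiating $-\Delta_0\psi_*=w_*$ gives $-\Delta_1\phi_0=\chi_0$. Since $r\Xi\sigma=-\psi_*'$, the eigenvalue equation reads $\chi\phi_0=\chi_0\phi$.

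Because $\Xi>0$, we can set $y=\chi/\chi_0\in H^1_{\rm loc}((0,1])$. Then $y(1)=0$ and $\phi=y\phi_0$. The Wronskian
\[
\mathcal W=r(\phi'\phi_0-\phi\phi_0')=r\phi_0^2\,y'
\]
satisfies $\mathcal W'=(m^2-1)\phi\phi_0/r$. Therefore, for $0<a<1$,
\[
\int_a^1\Big(r\phi_0^2\,(y')^2+\frac{m^2-1}r\,\phi^2\Big)dr=-y(a)\mathcal W(a).
\]
Since $\mathcal W(a)=O(a^2)$ and $\chi_0(a)\ge c_0a$ with $c_0>0$, the right side is $O(a|\chi(a)|)$. This tends to zero along a sequence $a\to0$, because $\int_0^1\chi^2r\,dr<\infty$. Hence $\phi_0y'=0$ almost everywhere.

The zeros of $\phi_0$ in $(0,1]$ are isolated, because $\phi_0=\phi_0'=0$ at a point forces $\phi_0''=-\chi_0\ne0$ there. So $y$ is constant. As $y(1)=0$, we conclude that $\chi=0$.
\end{proof}

\end{document}
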